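\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The slowest blow-up for the $L^2$-critical NLS on the line]
{The slowest blow-up for the $L^2$-critical nonlinear Schr\"odinger equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q55, 35B44}
\keywords{Schr\"odinger equation, log-log law, optimal constant, mass concentration, mass coordinate}

\begin{abstract}
We determine the slowest rate of finite time blow-up, with its exact constant, for $H^1$ solutions of $iu_t+u_{xx}+|u|^4u=0$ of arbitrary mass. Every solution which blows up at time $T$ satisfies
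\[
\limsup_{t\nearrow T}\frac{\|u_x(t)\|_2}{\|Q'\|_2}\Big(\frac{2\pi(T-t)}{\log|\log(T-t)|}\Big)^{1/2}\ge1,
\]
where $Q$ is the ground state. The log-log solutions of Merle and Rapha\"el give equality. We also show that any solution giving equality concentrates mass at exactly one point, that this mass is exactly $\|Q\|_2^2$, and that the blow-up profile is $Q$. No symmetry or closeness to $Q$ is assumed.
\end{abstract}

\maketitle

\section{introduction}

The subject of this paper is the focusing quintic equation
\begin{equation}\label{nls}
\begin{cases}
iu_t+u_{xx}+|u|^4u=0,\quad (t,x)\in[0,T)\times\R,\\
u(0,\cdot)=u_0\in H^1(\R).
\end{cases}
\end{equation}
Its scaling $u\mapsto\lambda^{1/2}u(\lambda^2t,\lambda x)$ leaves the $L^2$ norm unchanged. The mass $\|u(t)\|_2^2$ and the energy
\[
E=\tfrac12\|u_x(t)\|_2^2-\tfrac16\|u(t)\|_6^6
\]
do not depend on $t$. The ground state is $Q(x)=3^{1/4}(\cosh 2x)^{-1/2}$, and
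\[
M_Q:=\|Q\|_2^2=\frac{\sqrt3\,\pi}2,\qquad \|Q'\|_2^2=\frac{\sqrt3\,\pi}4 .
\]
Solutions of mass less than $M_Q$ are global \cite{W}. If the maximal time $T$ is finite, then $\|u_x(t)\|_2\gtrsim(T-t)^{-1/2}$ by the local theory \cite{C}, and mass concentrates as $t\nearrow T$ \cite{MT,HK}.

Formal arguments \cite{F,LPSS} predicted that stable blow-up is faster than $(T-t)^{-1/2}$ by a doubly logarithmic factor. Perelman \cite{P} constructed such solutions. For mass slightly above $M_Q$, Merle and Rapha\"el proved that the blow-up profile is $Q$ \cite{MR1}, and that solutions of negative energy obey the log-log law \cite{MR2}
\begin{equation}\label{loglog}
\lim_{t\nearrow T}\frac{\|u_x(t)\|_2}{\|Q'\|_2}\Big(\frac{2\pi(T-t)}{\log|\log(T-t)|}\Big)^{1/2}=1 .
\end{equation}
In this range of masses every other blow-up is faster \cite{R}. These results rest on a decomposition of the solution around $Q$. Recently Kwak and Kwon \cite{KK} went beyond that setting. They excluded the self-similar rate for general data, and obtained a correction of log-log order under radial symmetry.

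For large mass, the core of the solution could a priori consist of many interacting bubbles, or have no resemblance to $Q$. This raises two questions. Can such a core collapse more slowly than \eqref{loglog}? If not, must a solution with this rate look like a single ground state? To our knowledge both questions were open. We answer them for \eqref{nls}.

\

The constant $2\pi$ has the following well-known explanation (see \cite{SS}). Set
\[
\tau=T-t,\qquad s=\log(1/\tau).
\]
In the variables $s$ and $y=x/\sqrt\tau$, after removal of a quadratic phase, the equation acquires the repulsive potential $-y^2/16$. A soliton of width $1/\lambda$ leaks mass through the resulting barrier at the rate
\[
\exp\Big(-2\int_0^{4\lambda}\sqrt{\lambda^2-y^2/16}\,dy\Big)=e^{-2\pi\lambda^2}.
\]
As the mass is finite, this rate must typically be below $1/s$, which forces $2\pi\lambda^2\ge\log s$. We will show that no core with the same kinetic energy can do better than the soliton.

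\

For a solution which blows up at a finite time $T$, define
\[
\gamma(s)=\frac{\|u_x(t)\|_2}{\|Q'\|_2}\Big(\frac{2\pi\tau}{\log s}\Big)^{1/2},\qquad
\Gamma=\limsup_{s\to\infty}\gamma(s).
\]

\begin{thm}\label{sharp}
Let $u$ be a solution of \eqref{nls} which blows up at $T<\infty$. Then $\Gamma\ge1$. Moreover,
\begin{equation}\label{amp}
\limsup_{t\nearrow T}\frac{\|u(t)\|_\infty^2}{\|Q\|_\infty^2}\Big(\frac{2\pi\tau}{\log s}\Big)^{1/2}\ge1 .
\end{equation}
\end{thm}

Both bounds are attained by the solutions satisfying \eqref{loglog}. The first follows from a more precise inequality, in which each further concentration point, and any concentrated mass beyond $M_Q$, raises the constant.

\begin{thm}\label{main}
Suppose in addition that $\Gamma<\infty$. Then $|u(t)|^2dx$ converges weakly to a measure $\nu$ as $t\nearrow T$. This measure has at least one and at most $\Gamma^3$ atoms. Their masses $M_1,\dots,M_k$ satisfy $M_i\ge M_Q$ and
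\begin{equation}\label{mainineq}
\liminf_{S\to\infty}\frac1S\int_S^{2S}\gamma(s)^3\,ds\ \ge\ \sum_{i=1}^k\big(1+c\min\{1,M_i-M_Q\}\big),
\end{equation}
where $c>0$ is an absolute constant.
\end{thm}

Our last result describes the case of equality.

\begin{thm}\label{rigid}
Let $u$ be a solution of \eqref{nls} which blows up at $T<\infty$ with $\Gamma=1$. Then the following hold.
\begin{itemize}
\item[(1)] The measure $\nu$ has exactly one atom, and its mass is $M_Q$.
\item[(2)] The log-log law holds in the mean: $S^{-1}\int_S^{2S}|\gamma(s)-1|\,ds\to0$.
\item[(3)] With $\lambda(t)=\|Q'\|_2/\|u_x(t)\|_2$, there are real $x(t)$, $\vartheta(t)$ such that
\[
e^{i\vartheta(t)}\lambda(t)^{1/2}u\big(t,x(t)+\lambda(t)\,\cdot\,\big)\to Q\quad\text{in }\dot H^1\cap L^\infty\text{ as }t\nearrow T.
\]
\end{itemize}
\end{thm}

The proof uses the hydrodynamic form of \eqref{nls} in the Lagrangian mass coordinate, a classical device of one-dimensional gas dynamics. In this coordinate the pressure is cubic in the density. As a consequence, the cubic mean in time of the density satisfies the equation of a self-similar profile with an inequality, however the core moves. The tunnelling computation above then becomes a comparison argument for ordinary differential equations. The principle that finite mass limits the outgoing flux goes back to the formal theory and to \cite{MR2}. Our argument is restricted to one dimension, and we make no claim about $\liminf\gamma$.

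Section 2 contains estimates for high frequencies and for the solution away from the core. The theorems are proved in Section 3, using two lemmas on functions of one variable which are established in the Appendix.

\section{preliminary}

In this section $u$ is a blow-up solution with $\Gamma<\infty$, so that for $t$ near $T$
\begin{equation}\label{hyp}
\|u_x(t)\|_2\lesssim(\log s)^{1/2}\tau^{-1/2}.
\end{equation}
We fix $0<\delta<1/100$. Implicit constants may depend on $u$, on $\delta$, and on the integer $K$ below. Let $P_{\le N}$ be the Fourier multiplier with symbol $\varphi(\xi/N)$, where $\varphi$ is smooth, $0\le\varphi\le1$, $\varphi=1$ on $[-1,1]$ and $\varphi=0$ outside $[-2,2]$. We put $P_{>N}=1-P_{\le N}$ and $D=|\partial_x|$.

We quote the local smoothing and maximal function estimates of Kenig, Ponce and Vega \cite{KPV1,KPV2}.

\begin{lem}\label{kpv}
If $iw_t+w_{xx}=g$ on $[0,t]\times\R$, then, uniformly in $t$,
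\begin{equation}\label{smooth}
\|D^{1/2}w\|_{L^\infty_tL^2_x}+\|w_x\|_{L^\infty_xL^2_t}\lesssim\|D^{1/2}w(0)\|_2+\|g\|_{L^1_xL^2_t}.
\end{equation}
Also $\|e^{it\partial_x^2}f\|_{L^4_xL^\infty_t}\lesssim\|D^{1/4}f\|_2$.
\end{lem}

\subsection{High frequencies}
A high frequency interacts weakly with much lower ones. Iterating this gain, in the spirit of Dodson's long time Strichartz estimates \cite{D}, we find that frequencies well above $\tau^{-1/2}$ are negligible.

\begin{prop}\label{high}
Let $N(t)=s^\delta\tau^{-1/2}$. For every $K$ and all $t$ near $T$,
\[
\|P_{>N(t)}u(t)\|_2+\tau^{1/2}\|\partial_xP_{>N(t)}u(t)\|_2\lesssim s^{-K}.
\]
\end{prop}

\begin{proof}
Fix $t$ near $T$ and take all space-time norms on $[0,t]\times\R$. Put
\[
\Lambda=\|u\|_{L^4_xL^\infty_t}^4,\qquad
B(N)=\|D^{1/2}P_{>N}u(t)\|_2+\|\partial_xP_{>N}u\|_{L^\infty_xL^2_t}.
\]
Since $\|u\|_\infty^4\lesssim\|u_x\|_2^2$, we have $\|D^\theta(|u|^4u)\|_2\lesssim\|u_x\|_2^{2+\theta}$ for $0\le\theta\le1$. We use this with $\theta=\frac14,\frac12$ in Duhamel's formula. The homogeneous estimates of Lemma \ref{kpv}, Minkowski's inequality and \eqref{hyp} give, for every $N$,
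\begin{equation}\label{crude}
\Lambda\lesssim(\log s)^{9/2}\tau^{-1/2},\qquad B(N)\lesssim(\log s)^{5/4}\tau^{-1/4}.
\end{equation}

If $w=P_{\le N/10}u$, then $P_{>N}(|w|^4w)=0$. The operators $P_{\le N}$ have uniformly integrable kernels, so
\[
\|P_{>N}(|u|^4u)\|_{L^1_xL^2_t}\lesssim\big\||u|^4u-|w|^4w\big\|_{L^1_xL^2_t}
\lesssim\Lambda\|P_{>N/10}u\|_{L^\infty_xL^2_t}\lesssim\frac\Lambda NB(N/10).
\]
Let $N_l=10^ls^{\delta/2}\tau^{-1/2}$ and $\alpha_l=N_l^{1/2}B(N_l)$. For large $s$, \eqref{smooth} and \eqref{crude} imply
\[
\alpha_l\le CN_l^{1/2}\|D^{1/2}P_{>N_l}u_0\|_2+s^{-\delta/4}\alpha_{l-1},\qquad \alpha_0\lesssim s^\delta\tau^{-1/2}.
\]
The first term on the right has $\ell^2$ norm $O(\|u_0'\|_2)$. Hence, for each fixed $n$,
\[
\|\partial_xP_{>N_n}u(t)\|_2\lesssim\Big(\sum_{l\ge n}\alpha_l^2\Big)^{1/2}\lesssim1+s^{\delta-n\delta/4}\tau^{-1/2}.
\]
Choose $n$ with $n\delta/4\ge K+\delta$. For large $s$ we have $N(t)\ge2N_n$ and $1\le s^{-K}\tau^{-1/2}$. This proves the bound for the derivative, which implies the $L^2$ bound.
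\end{proof}

\subsection{The limiting measure}

\begin{lem}\label{measure}
There is a measure $\nu$ of total mass $\|u_0\|_2^2$ such that, for bounded Lipschitz $\psi$ and $t$ near $T$,
\begin{equation}\label{lip}
\Big|\int\psi|u(t)|^2dx-\int\psi\,d\nu\Big|\lesssim\|\psi'\|_\infty(\tau\log s)^{1/2}.
\end{equation}
It has at least one atom. Moreover, uniformly in closed sets $\Omega\subset\R$,
\begin{equation}\label{local}
\int_\Omega\big(|u(t)|^2+\tau|u_x(t)|^2\big)dx\lesssim s^{2\delta}\Big(\nu\big\{x:\dist(x,\Omega)\le s^{3\delta/2}\sqrt\tau\big\}+\frac1s\Big).
\end{equation}
\end{lem}

\begin{proof}
We have $|\frac d{dt}\int\psi|u|^2|\le2\|\psi'\|_\infty\|u\|_2\|u_x\|_2$, which is integrable up to $T$ by \eqref{hyp}. Thus the measures $|u(t)|^2dx$ are tight and converge, and \eqref{lip} holds.

For $t$ near $T$, the relation $\|u\|_\infty^4\|u\|_2^2\ge\|u\|_6^6=3\|u_x\|_2^2-6E$ gives $\|u\|_\infty^2\gtrsim\|u_x\|_2$. Since $|u(x)-u(x')|\le\|u_x\|_2|x-x'|^{1/2}$, some interval of length $\|u_x\|_2^{-1}$ carries mass $\gtrsim1$. These lengths tend to zero, so $\nu$ has an atom.

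We prove \eqref{local} at a time $t_1$, with corresponding values $\tau_1,s_1$. Take $K\ge1/\delta$ and
\[
\ell=s_1^\delta\sqrt{\tau_1},\qquad\psi(x)=\big(1+\dist(x,\Omega)/\ell\big)^{-K}.
\]
For $t\ge t_1$ we have $N(t)\ge1/\ell$, so $\psi(x)\le\psi(x')(1+N(t)|x-x'|)^K$. Young's inequality then gives $\|\psi\,\partial_xP_{\le N(t)}u\|_2\lesssim N(t)\|\psi u\|_2$. By Proposition \ref{high},
\begin{equation}\label{bern}
\|\psi u_x\|_2\lesssim N(t)\|\psi u\|_2+s^{-K}\tau^{-1/2}.
\end{equation}
As $|\psi'|\lesssim\psi/\ell$, it follows that
\[
\Big|\frac d{dt}\|\psi u\|_2^2\Big|\lesssim\frac{N(t)}\ell\|\psi u\|_2^2+\frac{s^{-K}\tau^{-1/2}}\ell .
\]
Now $\int_{t_1}^TN(t)\,dt\lesssim\ell$. Gronwall's inequality, applied backward from $T$, yields
\[
\|\psi u(t_1)\|_2^2\lesssim\int\psi^2d\nu+s_1^{-K}.
\]
Finally $\psi^2\le1/s_1$ where $\dist(x,\Omega)>s_1^{3\delta/2}\sqrt{\tau_1}$. Together with \eqref{bern} this proves \eqref{local}.
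\end{proof}

\subsection{The mass coordinate}\label{coord}
Let $v\in H^1(\R)$, $\rho=|v|^2$ and $m(y)=\int_{-\infty}^y\rho$. For $0<m<\|v\|_2^2$ define the position and the density of the label $m$ by
\[
Y(m)=\inf\{y:m(y)\ge m\},\qquad r(m)=\rho(Y(m)).
\]
On each component of $\{\rho>0\}$ the map $y\mapsto m(y)$ is a $C^1$ diffeomorphism, with $dm=\rho\,dy$ and $\rho_y=rr_m$. The images of the components have full measure, and $r$ vanishes outside them. Therefore $r\in H^1_0(0,\|v\|_2^2)$ and
\begin{equation}\label{lagr}
\int r_m^2\,dm\le4\|v_y\|_2^2,\qquad\int r^2dm=\|v\|_6^6,\qquad Y(m')-Y(m)\ge\int_m^{m'}\frac1r
\end{equation}
for $m<m'$.

\section{Proof of Theorems}

The exact constant comes from two lemmas. The first is a one-sided form of the tunnelling computation. It says that a density which is very small near the edge of the core must leave the edge with a large slope.

\begin{lem}\label{barrier}
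Let $0<d_0<d_1<d_2$ and $0<\delta<1$. Let $R\in W^{2,1}(d_0,d_2)$ be positive on $[d_0,d_2]$, with $R(d_0)\le d_1-d_0$. Let $G$ be concave and nondecreasing on $[0,d_2]$, with $G(0)=0$. Suppose that
\[
-G''\ge\frac1{4R},\qquad R''+\frac43R\ge(1-\delta)\frac G{R^2}
\]
in the sense of distributions on $(d_0,d_2)$. Then
\[
1+R'(d_2)+\frac43\int_{d_0}^{d_2}R\ \ge\ \Big(\frac2\pi(1-\delta)\log\frac{d_2}{d_1}\Big)^{1/2}.
\]
\end{lem}

The second lemma will convert the slopes at the two edges into kinetic energy, without loss, whatever the mass of the core.

\begin{lem}\label{sobolev}
Let $\omega>0$ and let $I=(p,q)$ be a bounded interval with $\omega|I|\ge\pi$. For $0\le f\in H^1_0(I)$ set
\[
\mathcal I(f)=\frac{2\omega}\pi\int_0^{\pi/(2\omega)}\frac{f(p+m)^3+f(q-m)^3}{\sin\omega m}\,dm,\qquad
\mathcal K(f)=\frac1{\pi\omega}\int_I(f'^2+\omega^2f^2).
\]
Then, with an absolute constant $c>0$,
\[
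\big(1+c\min\{1,\omega|I|-\pi\}\big)\,\mathcal I(f)\le\mathcal K(f)^{3/2}.
\]
\end{lem}

\smallskip

\noindent{\it Proof of Theorem \ref{main}.} There are four steps:

\noindent$\cdot$ \textit{Selecting time intervals on which the core is almost isolated,}\\
$\cdot$ \textit{Averaging the momentum equation,}\\
$\cdot$ \textit{Bounding the slope at the edges of the core,}\\
$\cdot$ \textit{Comparing with the ground state.}

\smallskip

By Lemma \ref{measure}, $\nu$ exists and has an atom. Fix finitely many distinct atoms $x_1,\dots,x_k$, with masses $M_i>0$. It suffices to prove $M_i\ge M_Q$ and \eqref{mainineq} for this family, since then $k\le\Gamma^3$. Constants may now depend on the family. Let $S$ be large and put
\[
L=S^{2\delta},\qquad\mu=S^{-1+8\delta},\qquad\omega_0=\frac2{\sqrt3}=\frac\pi{M_Q},\qquad A=\Big(\frac{3\log S}{2\pi}\Big)^{1/2}.
\]
The notation $o(1)$ refers to $S\to\infty$ with $\delta$ fixed, and is uniform in the parameter $\sigma$ below.

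\smallskip

\noindent{\it Step 1. Selecting time intervals.}
Call $\sigma\in[S,2S]$ \emph{good} if, for each $i$,
\[
\nu\big\{x:\tfrac12Le^{-(\sigma+L)/2}\le|x-x_i|\le4Le^{-(\sigma-L)/2}\big\}\le S^{-1+3\delta}.
\]
A given $x$ belongs to this annulus only for a set of $\sigma$ of measure $O(L)$. By Fubini's theorem and Chebyshev's inequality, all $\sigma\in[S,2S]$ are good except for a set of measure $O(S^{1-\delta})$.

Fix a good $\sigma$ and an index $i$. From now on $|s-\sigma|\le L$. Define
\[
v(s,y)=\tau^{1/4}u(t,x_i+\sqrt\tau\,y),\qquad\rho=|v|^2,\qquad j=2\operatorname{Im}(\bar vv_y),
\]
and let $m(s,y)$, $Y(s,m)$, $r(s,m)$ be associated with $v(s)$ as in Section \ref{coord}. By \eqref{hyp}, $\rho\lesssim(\log S)^{1/2}$. With $\Pi=4|v_y|^2-\rho_{yy}-\frac43\rho^3$, the local conservation laws of mass and momentum become
\begin{equation}\label{laws}
\rho_s+\big(j+\tfrac y2\rho\big)_y=0,\qquad j_s+\big(\Pi+\tfrac y2j\big)_y=-\tfrac12j,\qquad m_s=-\big(j+\tfrac y2\rho\big).
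\end{equation}
The integrated identities derived from \eqref{laws} below involve only quantities which are continuous on $H^1$. They are justified by approximation with smooth solutions on compact subintervals of $[0,T)$.

Since $s^{3\delta/2}\le L/2$ and $\sigma$ is good, \eqref{local} gives
\begin{equation}\label{annulus}
\int_{L\le|y|\le3L}\big(|v|^2+|v_y|^2\big)dy\lesssim S^{-1+5\delta}.
\end{equation}
Let $\zeta$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. By \eqref{laws} and \eqref{annulus}, the derivative in $s$ of $\int\zeta(y/L)\rho\,dy$ is $O(S^{-1+5\delta})$. So this integral varies by $O(S^{-1+7\delta})=o(\mu)$ on our time interval. It differs from $m(s,y)$ by $O(S^{-1+5\delta})$ when $L\le y\le3L$. The same reasoning applies on the left. Hence there are numbers $a,b$, independent of $s$, such that
\begin{equation}\label{labels}
a-\mu<m(s,-y)<a,\qquad b<m(s,y)<b+\mu\qquad(L\le y\le3L).
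\end{equation}
Let $\chi(y)=\zeta(|y|/L)$. By \eqref{labels} and \eqref{lip},
\begin{equation}\label{length}
b-a=\int\chi\rho\,dy+O(\mu)=M_i+o(1).
\end{equation}
Note that $|Y(s,m)|\le L$ for $a<m<b$.

The density is small near the two edges. More precisely,
\begin{equation}\label{edge}
r(s,a+d)+r(s,b-d)\lesssim S^\delta(d+\mu)^{1-\delta},\qquad 0<d\le S^{-3\delta}.
\end{equation}
To see this, let $y=Y(s,b-d)$ and $U=[y,y+1]$. Then $\int_U|v|^2\le d+\mu$ by \eqref{labels}. Proposition \ref{high} gives $v=w+w_1$, where $\|w_1\|_{H^1}\lesssim S^{-1}$ and $\|\partial_y^Kw\|_2\lesssim S^{K\delta}$. We apply the Gagliardo--Nirenberg inequality
\[
\|w\|_{L^\infty(U)}\lesssim\|w\|_{L^2(U)}+\|w\|_{L^2(U)}^{1-\frac1{2K}}\|\partial_y^Kw\|_{L^2(U)}^{\frac1{2K}}
\]
with $2K\ge1/\delta$, and obtain the bound for $r(s,b-d)=|v(y)|^2$. The left edge is symmetric.

\smallskip

\noindent{\it Step 2. Averaging the momentum equation.}
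Fix $0\le\beta_0\in C_c^\infty(-1,1)$ of integral one. Put $\beta(s)=L^{-1}\beta_0((s-\sigma)/L)$ and $\av g=\int\beta g\,ds$. On $(a,b)$ define
\[
R=\av{r^3}^{1/3},\qquad F=\tfrac13(R^3)''+\tfrac43R^3-2\av{rr_m^2},
\]
where primes denote derivatives in $m$. Here $R^3\in H^1$ and $\av{rr_m^2}\in L^1$, so $F$ is a distribution. It is minus the averaged pressure.

Let $h$ be smooth on $\R$, with $h'$ compactly supported in $(a,b)$. Set
\[
Z(s)=\int h(m(s,y))\,y\chi\rho\,dy,\qquad W(s)=\int h(m(s,y))\,\chi j\,dy .
\]
By \eqref{labels}, $\chi=1$ on the support of $h'(m)$, and $h(m)$ is constant on each half of $\{L\le|y|\le2L\}$. So \eqref{laws} gives
\begin{equation}\label{ZW}
Z_s-\tfrac12Z=W+e_1,\qquad W_s+\tfrac12W=\mathcal P+e_2,
\end{equation}
where
\[
\mathcal P=\int h'(m)(\rho\Pi-j^2)\,dy,
\]
\[
e_1=\int h(m)\,y\chi_y\big(j+\tfrac y2\rho\big)dy,\qquad e_2=\int h(m)\,\chi_y\big(\Pi+\tfrac y2j\big)dy .
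\]
In $e_2$ we move the two derivatives of $\rho_{yy}$ onto $\chi_y$. Then \eqref{annulus} shows that $|e_1|+|e_2|\lesssim(|h(a)|+|h(b)|)S^{-1+7\delta}$.

Using $4\rho|v_y|^2=\rho_y^2+j^2$, integrating by parts, and passing to the mass coordinate, we obtain
\begin{align*}
\mathcal P&=\int\Big(h'(m)\big(2\rho_y^2-\tfrac43\rho^4\big)+h''(m)\rho^2\rho_y\Big)dy\\
&=\int_a^b\Big(h'\big(2rr_m^2-\tfrac43r^3\big)+h''r^2r_m\Big)dm .
\end{align*}
Thus $\av{\mathcal P}=-\int Fh'$. On the other hand, two integrations by parts in \eqref{ZW} give
\[
\av{\mathcal P}=\int\big(\beta_{ss}-\tfrac14\beta\big)Z\,ds-\int\big(\tfrac12\beta-\beta_s\big)e_1\,ds-\av{e_2}.
\]
By \eqref{labels}, $Z=\int_a^bhY\,dm+O\big((|h(a)|+|h(b)|)L\mu\big)$. Set $\widetilde Y=\int\beta_{ss}Y\,ds$, so that $|\widetilde Y|\lesssim L^{-1}$. We arrive at
\begin{equation}\label{weak}
\int Fh'=\int_a^bh\big(\tfrac14\av Y-\widetilde Y\big)dm+O\big((|h(a)|+|h(b)|)S^{-1+10\delta}\big).
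\end{equation}
Taking first $h(a)=h(b)=0$, we see that $F$ is a Lipschitz function with the derivative displayed below. General $h$ then give its boundary values:
\begin{equation}\label{Feq}
F'=-\tfrac14\av Y+\widetilde Y,\qquad|F(a)|+|F(b)|\lesssim S^{-1+10\delta}.
\end{equation}

In particular $R^3\in W^{2,1}(a,b)$. Where $R>0$, the Cauchy--Schwarz inequality gives $RR'^2=\av{r^2r_m}^2/\av{r^3}\le\av{rr_m^2}$. Since $\frac13(R^3)''=R^2R''+2RR'^2$, we get the basic inequality
\begin{equation}\label{basic}
R^2\big(R''+\tfrac43R\big)\ge F\qquad\text{a.e. on }\{R>0\}.
\end{equation}

\smallskip

\noindent{\it Step 3. The slope at the edges.}
Let $G$ be the function on $[a,b]$ for which $G(a)=G(b)=0$ and $G'+\frac14\av Y$ is constant. Then $|G'|\le L$. By \eqref{lagr} and Jensen's inequality,
\begin{equation}\label{Geq}
-G''\ge\tfrac14\av{1/r}\ge\frac1{4R}.
\end{equation}
Hence $G$ is concave and $1/R$ is integrable. Write $d(m)=\min\{m-a,b-m\}$. From $R\lesssim(\log S)^{1/2}$, \eqref{length} and \eqref{Geq} we deduce
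\begin{equation}\label{Glow}
G(m)\gtrsim(\log S)^{-1/2}d(m).
\end{equation}
Also, $|F-G|\lesssim S^{-1+10\delta}+L^{-1}d(m)$ by \eqref{Feq}. Put
\[
d_0=S^{-1+11\delta},\qquad d_1=S^{-1+14\delta},\qquad d_2=S^{-3\delta}.
\]
On $J=[a+d_0,b-d_0]$ we have $|F-G|\lesssim S^{-\delta}d(m)$. Therefore $F\ge(1-\delta)G\ge0$ on $J$ when $S$ is large.

The function $R$ has no zero in $J$. Otherwise some component of $J\cap\{R>0\}$ has an endpoint $m_*$ with $R(m_*)=0$. On this component $R''$ is bounded below by \eqref{basic}. So $R(m)=O(|m-m_*|)$ there, contrary to the integrability of $1/R$. Thus $R\in W^{2,1}(J)$ and
\begin{equation}\label{Req}
R''+\tfrac43R\ge(1-\delta)\frac G{R^2}\ge0\qquad\text{on }J.
\end{equation}

We apply Lemma \ref{barrier} to $R(a+\cdot)$ and $G(a+\cdot)$. By \eqref{edge}, $R(a+d_0)\lesssim S^{-1+13\delta}=o(d_1)$. Next, $G(a+d_2)\le Ld_2=S^{-\delta}$, which is less than $G(\frac{a+b}2)$ by \eqref{Glow}. So the concave function $G$ increases on $[a,a+d_2]$. The remaining hypotheses are \eqref{Geq} and \eqref{Req}. The same holds at the other edge after reflection.

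We have $\log(d_2/d_1)=(1-17\delta)\log S$, $d_2\sup R=o(1)$, and $(\frac2\pi\log S)^{1/2}=\omega_0A$. With $p=a+d_2$ and $q=b-d_2$, we conclude for large $S$ that
\begin{equation}\label{slope}
R'(p),\ -R'(q)\ \ge\ (1-10\delta)\,\omega_0A .
\end{equation}
Moreover $r(s,p)\le1$ and $r(s,q)\le1$ by \eqref{edge}.

\smallskip

\noindent{\it Step 4. Comparing with the ground state.}
Let $I_i=(p,q)$, so that $|I_i|=M_i+o(1)$. For any $\omega\ge\omega_0$, \eqref{Req} gives $R''+\omega^2R\ge0$ on $I_i$. By variation of constants and \eqref{slope},
\begin{equation}\label{sturm}
R(p+m),\ R(q-m)\ \ge\ (1-10\delta)\frac{\omega_0}\omega A\sin\omega m-1
\end{equation}
for $0\le m\le\min\{\pi/\omega,|I_i|\}$. If $M_i<M_Q$, we take $\omega=\omega_0$ and $m=|I_i|$, and find $R(q)\to\infty$ as $S\to\infty$. This contradicts $R(q)\le1$. Hence $M_i\ge M_Q$.

Now take $\omega=(1+\delta)\omega_0$. For large $S$ we have $\omega|I_i|-\pi\ge M_i-M_Q\ge0$. Let
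\[
f_i(s,\cdot)=(r(s,\cdot)-1)_+\in H^1_0(I_i),\qquad A_\delta=\frac{1-10\delta}{1+\delta}A .
\]
By Minkowski's inequality, $\av{f_i^3}^{1/3}\ge R-1$. So \eqref{sturm} and $A\to\infty$ give
\begin{equation}\label{lower}
\av{\mathcal I(f_i)}\ge\frac4\pi\int_0^{\pi/2}\frac{(A_\delta\sin\theta-2)_+^3}{\sin\theta}\,d\theta=(1-o(1))A_\delta^3 .
\end{equation}

The function $r$ does not depend on the centre $x_i$. The intervals $I_i$ are disjoint for large $S$, because the labels in $I_i$ are located within $L\sqrt\tau$ of $x_i$. We use \eqref{lagr} and the energy identity $\frac43\|v\|_6^6=4\|v_y\|_2^2-8\tau E$. Since $8/(\pi\omega_0)=3/\|Q'\|_2^2$, they give
\begin{equation}\label{upper}
\sum_i\mathcal K(f_i)\le\frac{1+\delta}{\pi\omega_0}\big(8\tau\|u_x\|_2^2-8\tau E\big)=(1+\delta)A^2\big(\gamma(s)^2+o(1)\big).
\end{equation}
Apply Lemma \ref{sobolev} to each $f_i(s,\cdot)$, sum in $i$, and average in $s$. As $\sum_i\mathcal K(f_i)^{3/2}\le(\sum_i\mathcal K(f_i))^{3/2}$, \eqref{lower} and \eqref{upper} yield
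\[
\av{\gamma^3}\ge\frac{(1-10\delta)^3}{(1+\delta)^{9/2}}\sum_i\big(1+c\min\{1,M_i-M_Q\}\big)-o(1)
\]
for every good $\sigma$. The good $\sigma$ fill a proportion $1-o(1)$ of $[S,2S]$. Since $\gamma$ is bounded for large $s$, we also have $\int_S^{2S}\av{\gamma^3}\,d\sigma=\int_S^{2S}\gamma^3ds+O(L)$. Letting $S\to\infty$ and then $\delta\to0$, we obtain \eqref{mainineq}. \qed

\

\noindent{\it Proof of Theorem \ref{sharp}.}
If $\Gamma<\infty$, then $\Gamma\ge1$ by Theorem \ref{main}. To prove \eqref{amp} we may assume that its left side is finite. Then $\Gamma<\infty$, because $\|u_x\|_2^2\le2E+\frac13\|u\|_\infty^4\|u\|_2^2$. We use \eqref{sturm} with $\omega=\omega_0$ and $m=M_Q/2$. It shows that, for some $s\in[S-L,2S+L]$,
\[
\sqrt\tau\,\|u(t)\|_\infty^2\ge\sup R\ge(1-10\delta)A-1 .
\]
Here $A=\|Q\|_\infty^2(\log S/2\pi)^{1/2}$. Letting $S\to\infty$ and then $\delta\to0$ gives \eqref{amp}. \qed

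\

\noindent{\it Proof of Theorem \ref{rigid}.}
The left side of \eqref{mainineq} is at most $1$, which gives (1). The mean of $\gamma^3$ over $[S,2S]$ is at least $1-o(1)$, while $\gamma\le1+o(1)$. This gives (2).

We derive (3) from (1) by the compactness argument of Hmidi and Keraani. Let $t_n\nearrow T$ and $w_n=\lambda(t_n)^{1/2}u(t_n,\lambda(t_n)\,\cdot\,)$. Then $\|w_n'\|_2=\|Q'\|_2$ and $\|w_n\|_6^6\to3\|Q'\|_2^2$. Along a subsequence, the profile decomposition in $H^1$ \cite{HK} provides translations $y_n^l$, mutually diverging, and weak limits $w_n(\cdot+y_n^l)\rightharpoonup V_l$ with
\[
\sum_l\|V_l'\|_2^2\le\|Q'\|_2^2,\qquad\sum_l\|V_l\|_6^6=3\|Q'\|_2^2 .
\]
By (1), a fixed number of intervals of length $o(1)$ carry at most $M_Q+o(1)$ of the mass of $u(t_n)$. Hence $\sum_l\|V_l\|_2^2\le M_Q$.

Recall the sharp Gagliardo--Nirenberg inequality \cite{W}
\[
\|V\|_6^6\le3M_Q^{-2}\|V\|_2^4\|V'\|_2^2,
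\]
whose extremizers are the multiples of dilates and translates of $Q$. It forces one profile $V$ to be an extremizer with $\|V\|_2^2=M_Q$ and $\|V'\|_2=\|Q'\|_2$. So $V$ is $Q$ up to phase and translation. The equality $\|w_n'\|_2=\|V'\|_2$ upgrades the weak convergence to convergence in $\dot H^1$. Convergence in $L^\infty$ follows by interpolation with the $L^2$ bound. Since $t_n$ was arbitrary, (3) follows. \qed

\section{Appendix}

It remains to prove the two lemmas of Section 3.

\begin{proof}[Proof of Lemma \ref{barrier}]
Let $\kappa(m)=1+R'(m)+\frac43\int_{d_0}^mR$. This function is absolutely continuous and nondecreasing, and $R'\le\kappa-1$. For $d_1\le m\le d_2$ we therefore have
\[
0<R(m)\le R(d_0)+(m-d_0)(\kappa(m)-1)\le(m-d_0)\kappa(m).
\]
So $\kappa>0$ and $R\le m\kappa$ on $[d_1,d_2]$. On this interval define
\[
z(m)=\int_m^{d_2}\frac{dm'}{2m'\kappa(m')}.
\]
The hypotheses on $G$ give $G(m)\ge m\int_m^{d_2}(4R)^{-1}\ge mz(m)/2$. Consequently
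\[
\kappa'\ge\frac{(1-\delta)z}{2m\kappa^2},\qquad z'=-\frac1{2m\kappa}.
\]
Thus $\kappa^2+(1-\delta)z^2$ is nondecreasing, and is at most $\kappa(d_2)^2$. Changing variables from $m$ to $z$, we find
\[
\log\frac{d_2}{d_1}=\int_{d_1}^{d_2}2\kappa\,|z'|\,dm\le2\int_0^\infty\big(\kappa(d_2)^2-(1-\delta)z^2\big)_+^{1/2}dz=\frac{\pi\,\kappa(d_2)^2}{2\sqrt{1-\delta}},
\]
which implies the assertion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sobolev}]
By scaling we may take $\omega=1$. We use the inequality of Beckner \cite{B} and Bidaut-V\'eron and V\'eron \cite{BV} on $S^3$ with normalized measure,
\[
\|\phi\|_3^2\le\|\phi\|_2^2+\tfrac13\|\nabla\phi\|_2^2 .
\]
For $\phi=g(m)/\sin m$, where $m$ is the polar angle and $g\in H^1_0(0,\pi)$, it reads
\begin{equation}\label{beckner}
\frac\pi2\Big(\frac2\pi\int_0^\pi\frac{|g|^3}{\sin m}\,dm\Big)^{2/3}\le\frac13\int_0^\pi(g'^2+2g^2)\,dm .
\end{equation}

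On $[0,\pi/2]$ put $f_1(m)=f(p+m)$ and $f_2(m)=f(q-m)$. Set
\[
H_l=\int_0^{\pi/2}(f_l'^2-f_l^2)\quad(l=1,2),\qquad H=\int_{p+\pi/2}^{q-\pi/2}(f'^2+f^2).
\]
The function $g_l=f_l-f_l(\pi/2)\sin m$ vanishes at $0$ and $\pi/2$. Integration by parts and Poincar\'e's inequality give
\begin{equation}\label{Hl}
H_l=\int_0^{\pi/2}(g_l'^2-g_l^2)\ge\frac34\int_0^{\pi/2}g_l'^2\ge0 .
\end{equation}
By symmetry we may assume $\Delta:=f_1(\pi/2)^2-f_2(\pi/2)^2\ge0$. Since $2|ff'|\le f'^2+f^2$, we have $\Delta\le H$.

We join $f_1$ to $f_2$ with the help of $\psi(m)=\sinh(\sqrt2\,m)/\sinh(\pi/\sqrt2)$, which satisfies
\[
\frac13\int_0^{\pi/2}(\psi'^2+2\psi^2)=\frac{\sqrt2}3\coth\frac\pi{\sqrt2}<0.49 .
\]
For $0\le m\le\pi/2$ let $g(m)=f_1(m)$ and $g(\pi-m)=(f_2(m)^2+\Delta\,\psi(m)^2)^{1/2}$. Then $g\in H^1_0(0,\pi)$, and
\[
g(\pi-m)\ge f_2(m),\qquad g'(\pi-m)^2\le f_2'(m)^2+\Delta\,\psi'(m)^2 .
\]
So \eqref{beckner} gives
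\[
\frac\pi2\,\mathcal I(f)^{2/3}\le\frac13\sum_{l=1,2}\int_0^{\pi/2}(f_l'^2+2f_l^2)+0.49\,H .
\]
We subtract this from $\frac\pi2\mathcal K(f)=\frac12\sum_l\int_0^{\pi/2}(f_l'^2+f_l^2)+\frac12H$ and obtain
\begin{equation}\label{rem}
\frac\pi2\big(\mathcal K(f)-\mathcal I(f)^{2/3}\big)\ge\frac16(H_1+H_2)+\frac1{100}H .
\end{equation}

Let $\eta=\min\{1,|I|-\pi\}$. The Sobolev inequality on the middle interval gives $\eta f_l(\pi/2)^2\le CH$, with $C$ absolute. Together with \eqref{Hl}, this shows $\eta\,\mathcal K(f)\le C(H_1+H_2+H)$. By \eqref{rem}, $\mathcal I(f)^{2/3}\le(1-c\eta)\mathcal K(f)$ for an absolute $c\in(0,1)$, and the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B} W. Beckner, \emph{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}, Ann. of Math. (2) 138 (1993), 213--242.

\bibitem{BV} M.-F. Bidaut-V\'eron and L. V\'eron, \emph{Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations}, Invent. Math. 106 (1991), 489--539.

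\bibitem{C} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem{D} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\ge3$}, J. Amer. Math. Soc. 25 (2012), 429--463.

\bibitem{F} G. M. Fraiman, \emph{Asymptotic stability of manifold of self-similar solutions in self-focusing}, Sov. Phys. JETP 61 (1985), 228--233.

\bibitem{HK} T. Hmidi and S. Keraani, \emph{Blowup theory for the critical nonlinear Schr\"odinger equations revisited}, Int. Math. Res. Not. (2005), no. 46, 2815--2828.

\bibitem{KPV1} C. E. Kenig, G. Ponce and L. Vega, \emph{Oscillatory integrals and regularity of dispersive equations}, Indiana Univ. Math. J. 40 (1991), 33--69.

\bibitem{KPV2} C. E. Kenig, G. Ponce and L. Vega, \emph{Small solutions to nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993), 255--288.

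\bibitem{KK} B. Kwak and S. Kwon, \emph{A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr\"odinger equation}, arXiv:2602.21968.

\bibitem{LPSS} M. J. Landman, G. C. Papanicolaou, C. Sulem and P.-L. Sulem, \emph{Rate of blowup for solutions of the nonlinear Schr\"odinger equation at critical dimension}, Phys. Rev. A 38 (1988), 3837--3843.

\bibitem{MR1} F. Merle and P. Rapha\"el, \emph{On universality of blow-up profile for $L^2$ critical nonlinear Schr\"odinger equation}, Invent. Math. 156 (2004), 565--672.

\bibitem{MR2} F. Merle and P. Rapha\"el, \emph{On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. 19 (2006), 37--90.

\bibitem{MT} F. Merle and Y. Tsutsumi, \emph{$L^2$ concentration of blow-up solutions for the nonlinear Schr\"odinger equation with critical power nonlinearity}, J. Differential Equations 84 (1990), 205--214.

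\bibitem{P} G. Perelman, \emph{On the formation of singularities in solutions of the critical nonlinear Schr\"odinger equation}, Ann. Henri Poincar\'e 2 (2001), 605--673.

\bibitem{R} P. Rapha\"el, \emph{Stability of the log-log bound for blow up solutions to the critical non linear Schr\"odinger equation}, Math. Ann. 331 (2005), 577--609.

\bibitem{SS} C. Sulem and P.-L. Sulem, \emph{The Nonlinear Schr\"odinger Equation: Self-Focusing and Wave Collapse}, Springer, 1999.

\bibitem{W} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983), 567--576.

\end{thebibliography}

\end{document}
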